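\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vr}{\leqslant_{vr}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
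\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Virtual retractions in arithmetic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Property (VRC) asks that each cyclic subgroup of a group be a retract of some finite index subgroup. We establish it for all cocompact arithmetic lattices of the simplest type in $\PU(n,1)$, and for all arithmetic lattices in $\PO(n,1)$ other than the triality lattices in dimension $7$. Thus every closed geodesic in one of the corresponding manifolds becomes non-trivial in the rational homology of a finite cover.

These complex hyperbolic lattices are not virtually special, and the proof uses neither hypersurfaces nor cube complexes. It rests on a criterion which turns a cocycle with values in the Weil representation into a homomorphism to a Euclidean-by-finite group that is injective on a prescribed cyclic subgroup.
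\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $G$ be a group. One says that $H\leqslant G$ is a \emph{virtual retract}, and writes $H\vr G$, when the identity map of $H$ extends to a homomorphism onto $H$ from a subgroup of finite index in $G$. If this is so for all cyclic subgroups $H$, then $G$ has property \emph{(VRC)}. The property goes back to Long and Reid \cite{LR}, and its general theory is due to Minasyan \cite{Min}. Merladet Urig\"uen and Minasyan \cite[Corollary~1.3]{MM} showed that it holds exactly when each cyclic subgroup injects into a finitely generated virtually abelian quotient of $G$. For graphs of virtually abelian groups they characterized it by means of homomorphisms to \emph{Euclidean-by-finite groups}, that is, to groups $\R^m\rtimes Q$ with $Q$ finite and acting orthogonally.

For the fundamental group of a closed negatively curved manifold, (VRC) implies that every closed geodesic has an elevation to a finite cover whose rational homology class is non-zero. It is therefore a strong form of virtual positivity of the first Betti number. In this paper we prove it for the two classical families of arithmetic manifolds for which virtual positivity is known.

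\subsection{Property (VRC) for lattices}
Because of property (T), a lattice in a non-compact simple Lie group with trivial centre can have (VRC) only if it acts on a real or a complex hyperbolic space. The arithmetic lattices that concern us are described in Subsection~\ref{subsec:lattices}.

In the real case, finite index subgroups with infinite abelianization were found by Millson \cite{Mil} for lattices of the first type, and by Li and Millson \cite{LM} and Raghunathan and Venkataramana \cite{RV} for lattices of the second type. Bergeron, Haglund and Wise \cite{BHW} used totally geodesic hypersurfaces to prove that lattices of the first type are virtually special, and Agol \cite{Agol} proved the same for all cocompact lattices in dimension $3$. Virtually special groups have (VRC) \cite{Min}. Lattices of the second type, which exist in every odd dimension $n\ge5$, give manifolds with no closed totally geodesic hypersurfaces, so the method of \cite{BHW} does not apply to them.

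In the complex case, Kazhdan \cite{Kaz} used theta series to show that arithmetic lattices of the simplest type virtually map onto $\Z$. Here cubical methods are ruled out: by a theorem of Py \cite{Py}, no cocompact lattice in $\PU(n,1)$, $n\ge2$, is virtually special. The closest earlier result is due to Agol and Stover \cite{AS}. They showed that one particular Deligne--Mostow lattice in $\PU(2,1)$ is virtually RFRS, which is stronger than having (VRC). We know of no other commensurability class of lattices in $\PU(n,1)$, $n\ge 2$, for which (VRC) appears in the literature. Our main result is the following.

\begin{thm}\label{thm:complex}
Let $\Gamma\leqslant\PU(n,1)$, $n\ge2$, be an arithmetic lattice of the simplest type. Then $\langle g\rangle\vr\Gamma$ for every loxodromic element $g\in\Gamma$. In particular, if $\Gamma$ is cocompact then it has (VRC).
\end{thm}

Cocompactness is necessary in the last claim. A non-uniform lattice in $\PU(n,1)$ contains the integral Heisenberg group, which does not have (VRC) by \cite[Proposition~9.1]{Min}.

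\begin{ex}
Let $E=\Q(\sqrt2,\sqrt{-5})$, and let $\Gamma$ be the group of matrices in $\mathrm{SL}(n+1,\cO_E)$ preserving the form $-\sqrt2\,|v_0|^2+|v_1|^2+\dots+|v_n|^2$. Then $\Gamma$ has (VRC) for every $n\ge2$.
\end{ex}

Real hyperbolic lattices of the first two types virtually embed in complex hyperbolic lattices of the simplest type. This leads to our second theorem, whose new content is the case of the second type.

\begin{thm}\label{thm:real}
Let $\Gamma\leqslant\PO(n,1)$, $n\ge2$, be an arithmetic lattice. If $n=7$, assume that $\Gamma$ is not a triality lattice. Then $\Gamma$ has (VRC).
\end{thm}

The excluded lattices behave differently: Bergeron and Clozel \cite{BC} proved that all their congruence subgroups have finite abelianization.

\subsection{The main criterion}
Kazhdan's construction supplies many holomorphic $1$-forms. To see that such a form is cohomologically non-trivial on a compact complex submanifold, it suffices to check that its restriction is non-zero at one point. There is no such local test on a closed geodesic, where a non-zero form may well be exact. One has to exclude cancellation in a period integral, and the length of the path of integration grows with the level of the form.

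We do this in a general setting. The metaplectic group $\Mp(2d,\R)$ acts on the Schwartz space $\cS=\cS(\R^d)$ preserving the $L^2$-norm (see Subsection~\ref{subsec:Weil}). Given a homomorphism $\omega:\Gamma\to\Mp(2d,\R)$, a \emph{cocycle} is a map $b:\Gamma\to\cS$ with $b(gg')=b(g)+\omega(g)b(g')$ for all $g,g'\in\Gamma$.

\begin{thm}\label{thm:criterion}
Let $\Gamma$ be a finitely generated group, let $\omega:\Gamma\to\Mp(2d,\Z)$ be a homomorphism, where $d\ge2$, and let $b:\Gamma\to\cS$ be a cocycle. Suppose that $\gamma\in\Gamma$ satisfies the following conditions:
\begin{itemize}
\item[(a)] the image of $\gamma$ in $\Sp(2d,\Z)$ is semisimple and has infinite order;
\item[(b)] $\liminf_{m\to\infty}\frac1m\|b(\gamma^m)\|^2>0$.
\end{itemize}
Then some homomorphism from $\Gamma$ to a Euclidean-by-finite group is injective on $\langle\gamma\rangle$. In particular, $\langle\gamma\rangle\vr\Gamma$.
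\end{thm}

Let us outline the proof. For each even $\ell$, theta series give an equivariant map from $\cS$ to a finite dimensional space $\cH_\ell$, on which $\Gamma$ acts through a finite group. The cocycle makes this into an affine action, and we must choose $\ell$ so that $\gamma$ has no fixed point. This comes down to the non-vanishing of a sum of matrix coefficients, taken over the powers of $\gamma$ modulo $\ell$. In Section~\ref{sec:finite} we show that the coefficient of a matrix is small unless that matrix is congruent to a rational matrix of small height. In Section~\ref{sec:moduli} we construct levels at which very few powers of $\gamma$ have small height, and at which those of bounded height are only the obvious ones. In Section~\ref{sec:euclid} we conclude that along these levels, after $\gamma$ is replaced by a power, the sum converges to the quantity in (b). The cocycle needed for Theorem~\ref{thm:complex} is described in Section~\ref{sec:cocycle}.

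Several of the ingredients have a history. The cocycle is the one underlying Kazhdan's theorem (see \cite{Kaz} and \cite[Chapter~VIII]{BW}), and the passage from orthogonal to unitary groups is the one used in \cite{RV}. Theorem~\ref{thm:criterion} is analogous to Veech's Liv\v{s}ic-type theorem for toral automorphisms \cite{Vee}. The operators on $\cH_\ell$ are known as quantum cat maps, and for $d=1$ Faure, Nonnenmacher and De~Bi\`evre \cite{FND} built eigenvectors by summing a wave packet over a short period. Products of primes $p$ with $p-1$ free of large prime factors are a standard source of short periods; compare \cite{EPS}. Rohrlich \cite{Roh} used moduli at which units have small order to prove non-vanishing of twisted $L$-functions.

\subsection{Applications}
Since (VRC) passes to subgroups, we obtain a virtual Betti number theorem for arbitrary finitely generated subgroups of these lattices, with no geometric or arithmetic hypothesis on the subgroup.

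\begin{cor}\label{cor:betti}
Let $\Gamma$ be a cocompact lattice as in Theorem~\ref{thm:complex}, or a lattice as in Theorem~\ref{thm:real}. Then every infinite finitely generated subgroup $H\leqslant\Gamma$ has a finite index subgroup mapping onto $\Z$. If $H$ is not virtually abelian, then the first Betti numbers of its finite index subgroups are unbounded.
\end{cor}

Few groups of finite cohomological dimension are known to have (VRC) without being virtually special. The principal examples are the lattices of Agol and Stover (see the discussion in \cite{HWY}) and, by recent work of Wu and Ye \cite{WY}, braid groups. Theorem~\ref{thm:complex} and \cite{Py} immediately give many more.

\begin{cor}
For every $n\ge2$ there are infinitely many pairwise incommensurable closed complex hyperbolic $n$-manifolds whose fundamental groups have (VRC) and are not virtually special.
\end{cor}

\section{Background}
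We write $X\ll Y$ if $X\le CY$ for some constant $C$, and we set $e(t)=\exp(2\pi it)$.

\subsection{Virtual retracts}
We will use the homological description of cyclic virtual retracts.

\begin{lemma}\label{lem:vr}
Let $G$ be a finitely generated group and let $g\in G$ have infinite order. The following are equivalent:
\begin{itemize}
\item[(i)] $\langle g\rangle\vr G$;
\item[(ii)] there are a finite index subgroup $H\leqslant G$, a homomorphism $\psi:H\to\R$ and $m\in\N$ such that $g^m\in H$ and $\psi(g^m)\ne0$.
\end{itemize}
If $G$ is residually finite and (ii) holds for all $g$ of infinite order, then $G$ has (VRC).
\end{lemma}

\begin{proof}
Clearly (i) implies (ii). A subgroup which injects into a finitely generated virtually abelian quotient of $G$ is a virtual retract, by \cite[Lemma~3.2 and Corollary~4.3]{Min}. If (ii) holds, then $\langle g\rangle$ injects into $G/[H_0,H_0]$, where $H_0$ is the normal core of $H$. This gives (i). Finally, a finite subgroup of a residually finite group injects into a finite quotient.
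\end{proof}

Condition (ii) is inherited by subgroups containing $g$. It is unaffected when $G$ is replaced by a finite index subgroup and $g$ by a positive power lying in it.

\subsection{Arithmetic lattices}\label{subsec:lattices}
Let $F\subset\R$ be a totally real number field and let $E$ be a totally imaginary quadratic extension of $F$, with ring of integers $\cO_E$. Let $h$ be a Hermitian form on $E^{n+1}$ which has signature $(n,1)$ at the given embedding of $F$ and is definite at all the others. The image of $\SU(h,\cO_E)$ in $\PU(n,1)$ is a lattice. Lattices commensurable with a conjugate of such an image are said to be \emph{of the simplest type}. For $n\ge2$ they are cocompact precisely when $F\ne\Q$.

An element of $\SU(n,1)$, or its image in $\PU(n,1)$, is \emph{loxodromic} if it has an eigenvalue of modulus greater than $1$. Such elements are diagonalizable. In a cocompact real or complex hyperbolic lattice every element of infinite order is loxodromic. All our lattices are finitely generated and linear, hence residually finite and virtually torsion-free.

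Now let $\cA$ be a central simple $F$-algebra with an $F$-linear involution $*$. Assume that at each real place of $F$ the pair $(\cA,*)$ becomes $M_{n+1}(\R)$ with the adjoint involution of a quadratic form, and that this form has signature $(n,1)$ at the given place and is definite at the others. The elements $g$ of an order in $\cA$ which have reduced norm $1$ and satisfy $g^*g=1$ give a lattice in $\PO(n,1)$. Lattices commensurable with its conjugates are of the \emph{first type} if $\cA\cong M_{n+1}(F)$. Otherwise $\cA$ is a matrix algebra over a quaternion division algebra, and they are of the \emph{second type}.

For $n\ge4$, every arithmetic lattice in $\PO(n,1)$ is of the first or second type, except when $n=7$, where the forms of type ${}^3D_4$ and ${}^6D_4$ give the \emph{triality lattices}. For all $n$, the non-uniform arithmetic lattices are of the first type. See \cite{Tits,LM}.

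\subsection{The Weil representation}\label{subsec:Weil}
The facts in this subsection can be found in \cite[Chapters~1 and~4]{Fol}. Give $\R^{2d}=\R^d\times\R^d$ the symplectic form $\langle(a,a'),(c,c')\rangle=a\cdot c'-c\cdot a'$, and define unitary operators on $L^2(\R^d)$ by
\[
\bigl(\rho(a,a')f\bigr)(u)=e\bigl(a'\cdot u+\tfrac12a\cdot a'\bigr)f(u+a).
\]
Then $\rho(v)\rho(w)=e(\frac12\langle v,w\rangle)\rho(v+w)$. We denote Hermitian inner products by $(\cdot,\cdot)$. For $f,f'\in\cS$ the function $w\mapsto(\rho(w)f,f')$ is a Schwartz function on $\R^{2d}$.

The \emph{metaplectic group} $\Mp(2d,\R)$ is a connected group of unitary operators on $L^2(\R^d)$ which double covers $\Sp(2d,\R)$. If $U$ lies over $A$ then
\begin{equation}\label{eq:egorov}
U\rho(w)U^{-1}=\rho(Aw)\quad\text{for all }w\in\R^{2d}.
\end{equation}
This group preserves the Fr\'echet space $\cS$ and acts on it smoothly. We write $\Mp(2d,\Z)$ for the preimage of $\Sp(2d,\Z)$.

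\section{Finite quotients of the Weil representation}\label{sec:finite}
In this section $d\ge2$ is fixed and $\ell$ is a positive even integer. Let $\cH_\ell$ be the space of functions $(\Z/\ell)^d\to\C$ with its standard inner product. Define a surjective linear map $\theta_\ell:\cS\to\cH_\ell$ by
\[
(\theta_\ell f)(j)=\ell^{-d/4}\sum_{m\in\Z^d,\ m\equiv j\ (\mathrm{mod}\ \ell)}f\bigl(m/\sqrt\ell\bigr).
\]
The first two lemmas are classical, and we include their short proofs.

\begin{lemma}\label{lem:poisson}
For all $f,f'\in\cS$ we have
\begin{equation}\label{eq:poisson}
(\theta_\ell f,\theta_\ell f')=\sum_{v\in\Z^{2d}}\bigl(\rho(\sqrt\ell\,v)f,f'\bigr).
\end{equation}
In particular, $(\theta_\ell f,\theta_\ell f')\to(f,f')$ as $\ell\to\infty$. Moreover, every continuous linear functional on $\cS$ which is invariant under $\rho(\sqrt\ell\,\Z^{2d})$ factors through $\theta_\ell$.
\end{lemma}

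\begin{proof}
As $\ell$ is even, $(\rho(a,a')f)(u)=e(a'\cdot u)f(u+a)$ for $a,a'\in\sqrt\ell\,\Z^d$. Poisson summation in $a'$ turns the right-hand side of \eqref{eq:poisson} into
\[
\ell^{-d/2}\sum_{a\in\sqrt\ell\,\Z^d}\ \sum_{m\in\Z^d}f\bigl(m/\sqrt\ell+a\bigr)\overline{f'\bigl(m/\sqrt\ell\bigr)},
\]
which is the left-hand side. The limit follows from the rapid decay of $(\rho(w)f,f')$. An invariant distribution is annihilated by the functions $e(\sqrt\ell\,u_i)-1$, $i=1,\dots,d$, so it is a sum of point masses on $\ell^{-1/2}\Z^d$. Invariance under translations makes the masses periodic, which proves the last claim.
\end{proof}

The right-hand side of \eqref{eq:poisson} is preserved by $\Mp(2d,\Z)$, in view of \eqref{eq:egorov}. It is also preserved by $\rho(v/\sqrt\ell)$ for $v\in\Z^{2d}$, since this operator commutes with $\rho(\sqrt\ell\,\Z^{2d})$. So all these operators descend to unitary operators on $\cH_\ell$. We keep the notation $U$ for the operator induced by $U\in\Mp(2d,\Z)$, and write $\rho_\ell(v)$ for the one induced by $\rho(v/\sqrt\ell)$. Explicitly,
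\[
\bigl(\rho_\ell(a,a')\phi\bigr)(j)=e\Bigl(\frac{a'\cdot j}{\ell}+\frac{a\cdot a'}{2\ell}\Bigr)\phi(j+a).
\]
Thus $\rho_\ell(v)$ depends only on $v$ modulo $2\ell$. As $v$ runs over representatives of $(\Z/\ell)^{2d}$, the operators $\ell^{-d/2}\rho_\ell(v)$ form an orthonormal basis of $\mathrm{End}(\cH_\ell)$ for the Hilbert--Schmidt inner product.

\begin{lemma}\label{lem:finite}
If $U\in\Mp(2d,\Z)$ lies over a matrix congruent to $I$ modulo $2\ell$, then $U$ acts on $\cH_\ell$ as a scalar. The group $\Mp(2d,\Z)$ acts on $\cH_\ell$ through a finite quotient.
\end{lemma}

\begin{proof}
By \eqref{eq:egorov}, such an element $U$ commutes with every $\rho_\ell(v)$, so it is a scalar. These elements form a finite index subgroup of $\Mp(2d,\Z)$. Its abelianization is finite, because $\Sp(2d,\Z)$ has property (T) for $d\ge2$ \cite[Chapter~1]{BHV}.
\end{proof}

We will need to know that the scalar is equal to $1$ in the cases of interest. Let $\kappa$ be the exponent of the finite group through which $\Mp(2d,\Z)$ acts on $\cH_2$.

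\begin{lemma}\label{lem:phase}
Let $U\in\Mp(2d,\Z)$ lie over $A$. Let $N\in\N$ be squarefree, and suppose that the characteristic polynomial of $A$ is a product of linear factors modulo each prime dividing $N$. Then $1$ is an eigenvalue of $U^\kappa$ on $\cH_{2N}$.
\end{lemma}

\begin{proof}
For each prime $p\mid N$ the matrix $A$ preserves a Lagrangian subspace of $(\Z/p)^{2d}$. Indeed, an eigenvector $v$ spans an invariant isotropic line, and one continues by induction in $v^\perp/\langle v\rangle$. Let $\Lambda\leqslant\Z^{2d}$ consist of the vectors whose reductions lie in these subspaces. Then $\Lambda$ is $A$-invariant, contains $N\Z^{2d}$, has index $N^d$ and satisfies $\langle\Lambda,\Lambda\rangle\subseteq N\Z$. Hence $N^{-1/2}\Lambda$ has covolume $1$ and the symplectic form is integral on it. It therefore has a symplectic basis, that is, $N^{-1/2}\Lambda=g\Z^{2d}$ for some $g\in\Sp(2d,\R)$.

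Let $R\in\Mp(2d,\R)$ lie over $g$. Then $R^{-1}UR\in\Mp(2d,\Z)$, so the surjection $\theta_2R^{-1}:\cS\to\cH_2$ satisfies
\[
\theta_2R^{-1}U^\kappa=\theta_2(R^{-1}UR)^\kappa R^{-1}=\theta_2R^{-1}.
\]
By \eqref{eq:egorov} this surjection is invariant under $\rho(w)$ for all $w$ in $\sqrt2\,g\Z^{2d}=\sqrt{2/N}\,\Lambda$, a lattice containing $\sqrt{2N}\,\Z^{2d}$. By Lemma~\ref{lem:poisson} it factors through $\theta_{2N}$. So $\cH_{2N}$ has a non-zero quotient on which $U^\kappa$ acts trivially.
\end{proof}

\begin{defn}
Let $N\in\N$ and let $A$ be a square matrix over $\Z$ or $\Z/N$. The \emph{height} $\hgt_N(A)$ is the least $T\in\N$ for which there exist an integer $q$ with $1\le q\le T$ and an integer matrix $B$ with entries in $[-T,T]$ such that $qA\equiv B\pmod N$.
\end{defn}

Note that $\hgt_N(A)\le N$, and that $\hgt_N(A)\le\hgt_{2N}(A)$ for an integer matrix $A$.

\begin{prop}\label{prop:decay}
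Let $f\in\cS$. For every even $\ell$ and every $U\in\Mp(2d,\Z)$, lying over $A$, we have
\[
|(U\theta_\ell f,\theta_\ell f)|\ll\hgt_\ell(A)^{-1/(4d)},
\]
where the implied constant depends only on $d$ and $f$.
\end{prop}

\begin{proof}
Set $\phi=\theta_\ell f$ and $\alpha(w)=|(\rho(w)f,f)|$. Apply Parseval's identity in $\mathrm{End}(\cH_\ell)$ to the rank one operators $(\cdot,\phi)\phi$ and $(\cdot,U\phi)U\phi$. Together with \eqref{eq:egorov}, it gives
\[
|(U\phi,\phi)|^2\le\ell^{-d}\sum_{v\in(\Z/\ell)^{2d}}|(\rho_\ell(v)\phi,\phi)|\,|(\rho_\ell(A^{-1}v)\phi,\phi)|.
\]
By \eqref{eq:poisson}, $|(\rho_\ell(v)\phi,\phi)|$ is at most the sum of $\alpha(v'/\sqrt\ell)$ over all $v'\equiv v\pmod\ell$. Consequently,
\begin{equation}\label{eq:latticesum}
|(U\phi,\phi)|^2\le\ell^{-d}\sum_{(v,w)\in M}\alpha\bigl(v/\sqrt\ell\bigr)\,\alpha\bigl(w/\sqrt\ell\bigr),
\end{equation}
where $M=\{(v,w)\in\Z^{2d}\times\Z^{2d}\mid v\equiv Aw \pmod\ell\}$.

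Let $1\le\mu_1\le\dots\le\mu_{4d}$ be the successive minima of the lattice $M$ in the Euclidean norm, and put $\mu=\mu_{2d}$. The symplectic form $\langle v,v'\rangle-\langle w,w'\rangle$ on $\R^{4d}$ takes values in $\ell\Z$ on $M$. Among any $2d+1$ linearly independent vectors there are two on which it does not vanish, so $\mu_{2d+1}\ge\sqrt\ell$.

The number of points of $M$ of norm at most $r$ is $\ll\prod_i(1+r/\mu_i)$, with a constant depending only on the dimension \cite{Henk}. For $r=R\sqrt\ell$ with $R\ge1$, this number is therefore
\[
\ll R^{4d}\,\ell^{(2d-1)/2}\bigl(1+\sqrt\ell/\mu\bigr).
\]
Since $\alpha$ decays rapidly, summing \eqref{eq:latticesum} over dyadic shells yields
\begin{equation}\label{eq:mu}
|(U\phi,\phi)|^2\ll\ell^{-1/2}+\mu^{-1}.
\end{equation}

We claim that $\hgt_\ell(A)\ll\mu^{2d}$. Choose $2d$ linearly independent vectors $(v_i,w_i)\in M$ of norm at most $\mu$. Let $X$ and $Y$ be the square matrices with columns $v_i$ and $w_i$ respectively, so that $X\equiv AY\pmod\ell$. If $\det Y\ne0$, the claim follows from the congruence $(\det Y)A\equiv X\,\mathrm{adj}(Y)$. If $\det Y=0$, Cramer's rule gives a non-zero integer vector $u$ with $Yu=0$ and $|u|\ll\mu^{2d-1}$. Then $Xu$ is divisible by $\ell$, and it is non-zero by linear independence. Hence $\hgt_\ell(A)\le\ell\le|Xu|\ll\mu^{2d}$, and the claim holds again.

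The claim and the inequality $\hgt_\ell(A)\le\ell$ show that the right-hand side of \eqref{eq:mu} is $\ll\hgt_\ell(A)^{-1/(2d)}$.
\end{proof}

\section{Powers of an integer matrix modulo $N$}\label{sec:moduli}
The decay in Proposition~\ref{prop:decay} is slow, so we need moduli for which powers of small height are very sparse. The goal of this section is the following statement.

\begin{prop}\label{prop:moduli}
Let $A\in\GL(2d,\Z)$ be a semisimple matrix of infinite order, let $L$ be a finite Galois extension of $\Q$ containing its eigenvalues, and let $J\in\N$. There is a sequence $(N_x)_{x\ge3}$ of odd squarefree integers tending to infinity, all of whose prime factors split completely in $L$, such that the cyclic groups $C_x=\langle A\rangle\leqslant\GL(2d,\Z/N_x)$ have the following properties.
\begin{itemize}
\item[(i)] The number of $t\in C_x$ with $\hgt_{N_x}(t)\le T$ is $\ll T^{5/J}$, uniformly in $x$ and $T\ge1$.
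\item[(ii)] For every $T\ge1$ there is $j_0\in\N$ such that, for all sufficiently large $x$, each $t\in C_x$ with $\hgt_{N_x}(t)\le T$ is the reduction of $A^j$ for some $|j|\le j_0$.
\end{itemize}
\end{prop}

We fix $A$, $L$ and $J$ for the rest of the section, and implied constants may depend on them.

\subsection{The moduli}
Write $\ord(N)$ for the order of $A$ modulo $N$. Let $\cP$ be the set of odd primes which split completely in $L$ and do not divide the discriminant of the minimal polynomial of $A$. It has density $1/[L:\Q]$ among all primes. For $p\in\cP$ the matrix $A$ is diagonalizable modulo $p$, so $\ord(p)$ divides $p-1$.

Call a finite subset of $\cP$ \emph{redundant} if every prime power which divides $\ord(p)$ for one of its members $p$ does so for at least $J$ of its members. A union of redundant sets is redundant. For an integer $x\ge3$, let $\cP_x$ be the largest redundant subset of
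\[
\cP'_x=\{p\in\cP\mid p\le x,\text{ and all prime factors of }p-1\text{ are at most }x/\log x\},
\]
and let $N_x$ be the product of the primes in $\cP_x$. The sets $\cP'_x$, and hence the sets $\cP_x$, increase with $x$. Thus $N_y$ divides $N_x$ whenever $y\le x$.

\begin{lemma}\label{lem:sieve}
The following statements hold, the first two as $x\to\infty$.
\begin{itemize}
\item[(a)] All but $o(x/\log x)$ of the primes $p\in\cP$ with $p\le x$ belong to $\cP_x$.
\item[(b)] $\log N_x\sim x/[L:\Q]$ and $\log\ord(N_x)=o(x)$.
\item[(c)] If $g$ divides $N_x$ then $\ord(N_x)/\ord(N_x/g)\le g^{1/J}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A prime $p\le x$ in $\cP\setminus\cP'_x$ has the form $mr+1$, where $r$ is prime and $m<\log x$. By the upper bound sieve \cite[Theorem~3.12]{HR}, the number of primes $r\le X$ such that $mr+1$ is prime is $\ll\frac{m}{\varphi(m)}X/\log^2X$, uniformly in $m$, where $\varphi$ is Euler's function. So the number of these primes $p$ is
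\[
\ll\frac{x}{\log^2x}\sum_{m<\log x}\frac1{\varphi(m)}\ll\frac{x\log\log x}{\log^2x}.
\]
Now start with $\cP'_x$ and repeat the following step for as long as possible: if some prime power divides $\ord(p)$ for at least one but fewer than $J$ of the remaining primes $p$, delete those primes. The final set is redundant, so it is contained in $\cP_x$. Each prime power is used at most once, and it is either a prime not exceeding $x/\log x$ or a proper power not exceeding $x$. Hence the number of deleted primes is $\ll x/\log^2x$.

(b) The first claim follows from (a) and the Chebotarev density theorem. The number $\ord(N_x)$ is the least common multiple of the numbers $\ord(p)$, $p\in\cP_x$. It has $\ll x/\log^2x$ distinct prime factors, and each prime power dividing it is at most $x$. So $\log\ord(N_x)\ll x/\log x$.

(c) Let $r$ be a prime dividing the ratio, and let $r^a$ be the largest power of $r$ dividing $\ord(N_x)$. There are at least $J$ primes $p\in\cP_x$ with $r^a\mid\ord(p)$. All of them divide $g$, because $r^a\nmid\ord(N_x/g)$. It follows that the $J$-th power of the ratio divides $\prod_{p\mid g}(p-1)$, which is at most $g$.
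\end{proof}

The next lemma is a version of Chevalley's theorem on congruence subgroups of unit groups \cite{Che}, in which the modulus is prescribed. We use a theorem of Schinzel \cite[Theorem~2]{Sch}: if $u\in L^\times$ and the splitting field of $X^M-u$ is abelian over $L$, then $u^\nu$ is an $M$-th power in $L$, where $\nu$ is the number of $M$-th roots of unity in $L$.

\begin{lemma}\label{lem:chevalley}
Let $Q,m\in\N$ and let $\Delta$ be the unit group of $\cO_L[1/Q]$. The following holds for all sufficiently large $x$. If $u\in\Delta$ satisfies $u\equiv1\pmod p$ for all $p\in\cP_x$ not dividing $Q$, then $u$ is an $m$-th power in $\Delta$.
\end{lemma}

\begin{proof}
Let $\nu$ be the number of roots of unity in $L$. Fix a prime $p_0\in\bigcup_x\cP_x$ not dividing $\nu Q$, and set $m'=m(p_0-1)$ and $M=\nu m'$. Let $L'$ be the field obtained from $L$ by adjoining all $M$-th roots of all elements of $\Delta$. It is a finite Galois extension of $\Q$, since $\Delta$ is finitely generated and Galois invariant, and it contains a primitive $M$-th root of unity $\zeta_M$.

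Let $\sigma\in\Gal(L'/L(\zeta_M))$. By Chebotarev's theorem, there is a set of primes $p\nmid MQ$ of positive density such that $\sigma$ is the Frobenius element of an unramified prime $\mathfrak P$ of $L'$ above $p$. These primes split completely in $L(\zeta_M)$, so they are congruent to $1$ modulo $M$, and all but finitely many of them lie in $\cP$. By Lemma~\ref{lem:sieve}.(a), for large $x$ the set $\cP_x$ contains such a prime for each $\sigma$. It also contains $p_0$.

Fix such an $x$, let $u$ be as in the statement, and choose $v\in L'$ with $v^M=u$. For $\sigma$, $p\in\cP_x$ and $\mathfrak P$ as above, the $M$-th root of unity $\sigma(v)/v$ is congruent to $v^{p-1}=u^{(p-1)/M}\equiv1$ modulo $\mathfrak P$. As $p\nmid M$, it is equal to $1$. Thus $v\in L(\zeta_M)$, and Schinzel's theorem gives $u^\nu=z^M$ for some $z\in L^\times$. Necessarily $z\in\Delta$, and $u=\zeta z^{m'}$ for a root of unity $\zeta\in L$. Modulo a prime of $L$ above $p_0$, whose residue field is $\Z/p_0$, both $u$ and $z^{m'}$ are congruent to $1$. Since $p_0\nmid\nu$, we conclude that $\zeta=1$.
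\end{proof}

\subsection{Counting powers of small height}
\begin{proof}[Proof of Proposition~\ref{prop:moduli}]
(i) By Lemma~\ref{lem:sieve}.(b), there is a constant $c\ge3$ such that for every $T\ge1$ the integer $y=\lceil c\log(3T)\rceil$ satisfies
\[
N_y>2T^2\quad\text{and}\quad\ord(N_y)\ll T^{1/J}.
\]
If $x\le y$ then $|C_x|\le\ord(N_y)$, and we are done. Suppose that $x>y$. It is enough to show that each fibre of the reduction map $C_x\to C_y$ contains at most $T^{4/J}$ elements of height at most $T$.

Let $t,t'$ be two such elements of one fibre, with $qt\equiv B$ and $q't'\equiv B'\pmod{N_x}$ as in the definition of height. The entries of $q'B-qB'$ are divisible by $N_y$ and have absolute value at most $2T^2$, so they vanish. Therefore $qq'(t-t')\equiv0\pmod{N_x}$. In other words, $t\equiv t'$ modulo $N_x/g$, where $g=\gcd(qq',N_x)\le T^2$. By Lemma~\ref{lem:sieve}.(c), the order of $t^{-1}t'$ in $C_x$ is at most $T^{2/J}$. A cyclic group has at most $R^2$ elements of order at most $R$, so for given $t$ there are at most $T^{4/J}$ possibilities for $t'$.

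(ii) Only finitely many pairs $(q,B)$ are relevant to a given $T$. We may disregard a pair if the congruence
\begin{equation}\label{eq:coincidence}
qA^s\equiv B\pmod{N_x}
\end{equation}
has a solution $s\in\Z$ for only finitely many $x$. Fix one of the other pairs. We will find $j\in\Z$ such that, for large $x$, \eqref{eq:coincidence} implies $A^s\equiv A^j\pmod{N_x}$.

If an integral linear form on matrices vanishes on all powers of $A$, then its value at $B$ is divisible by arbitrarily large $N_x$, and so it is zero. Hence $B/q=P(A)$ for some polynomial $P$ over $\Q$. Let $\lambda_1,\dots,\lambda_{2d}\in\cO_L^\times$ be the eigenvalues of $A$, and set $\tau_i=P(\lambda_i)$. If \eqref{eq:coincidence} holds, then $q(\tau_i-\lambda_i^s)/N_x$ is an eigenvalue of an integer matrix, so it lies in $\cO_L$. Thus
\begin{equation}\label{eq:eigen}
\tau_i\lambda_i^{-s}\equiv1\pmod p\quad\text{for all $i$ and all }p\in\cP_x\text{ with }p\nmid q.
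\end{equation}
In particular, $\tau_i\ne0$. Choose a multiple $Q$ of $q$ such that $\Delta=\cO_L[1/Q]^\times$ contains every $\tau_i$.

Consider the quotient of the direct product of $2d$ copies of $\Delta$ by the cyclic subgroup generated by $(\lambda_1,\dots,\lambda_{2d})$. By \eqref{eq:eigen} and Lemma~\ref{lem:chevalley}, the image of $(\tau_1,\dots,\tau_{2d})$ in this quotient is an $m$-th power for every $m\in\N$. The quotient is a finitely generated abelian group, so this image is trivial. Hence there is $j\in\Z$ with $\tau_i=\lambda_i^j$ for all $i$. As $A$ is semisimple, $B=qA^j$.

Now \eqref{eq:coincidence} gives $A^{s-j}\equiv I$ modulo every prime $p\in\cP_x$ not dividing $q$, and it remains to treat the primes dividing $q$. Some eigenvalue of $A$, say $\lambda_1$, is not a root of unity, so there is a homomorphism $\chi:\Delta\to\Z$ with $\chi(\lambda_1)>0$. Apply Lemma~\ref{lem:chevalley} with $m=\chi(\lambda_1)\ord(q)$. In view of \eqref{eq:eigen}, for large $x$ the element $\lambda_1^{j-s}$ is an $m$-th power in $\Delta$. Applying $\chi$, we see that $\ord(q)$ divides $s-j$. Thus $A^{s-j}\equiv I$ modulo every prime factor of $N_x$, as required.
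\end{proof}

\section{Homomorphisms to Euclidean-by-finite groups}\label{sec:euclid}
We now combine the two previous sections. The result is an asymptotic formula, from which the main criterion follows at once.

\begin{thm}\label{thm:limit}
Let $d\ge2$, and let $U_0\in\Mp(2d,\Z)$ lie over a semisimple matrix of infinite order. Then there are a positive power $U$ of $U_0$, even integers $\ell_x$ and positive integers $k_x$ such that $U^{k_x}$ acts trivially on $\cH_{\ell_x}$ and, for every $f\in\cS$,
\begin{equation}\label{eq:limit}
\lim_{x\to\infty}\ \sum_{s=0}^{k_x-1}(U^s\theta_{\ell_x}f,\theta_{\ell_x}f)=\lim_{m\to\infty}\frac1m\Bigl\|\sum_{j=0}^{m-1}U^jf\Bigr\|^2.
\end{equation}
In particular, both limits exist.
\end{thm}

\begin{proof}
Let $A_0$ be the matrix under $U_0$, and let $L$ be the splitting field of its characteristic polynomial. Choose a positive multiple $a$ of $\kappa$ such that $A=A_0^a$ is congruent to $I$ modulo $4$, and set $U=U_0^a$. Apply Proposition~\ref{prop:moduli} to $A$, $L$ and $J=40d$. Put $\ell_x=2N_x$ and $k_x=|C_x|$. Both tend to infinity, the latter because $A$ has infinite order.

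Since $N_x$ is odd, $A^{k_x}\equiv I\pmod{2\ell_x}$. So $U^{k_x}$ acts on $\cH_{\ell_x}$ as a scalar, by Lemma~\ref{lem:finite}. The prime factors of $N_x$ split completely in $L$, so Lemma~\ref{lem:phase} applies to $U_0$ and shows that $U$ has a non-zero fixed vector in $\cH_{\ell_x}$. Hence the scalar is $1$.

Write $c_x(s)=(U^s\theta_{\ell_x}f,\theta_{\ell_x}f)$ and $c(s)=(U^sf,f)$. The function $c_x$ has period $k_x$, so the sum on the left of \eqref{eq:limit} may be taken over $I_x=\Z\cap(-k_x/2,k_x/2]$. By Lemma~\ref{lem:poisson},
\begin{equation}\label{eq:pointwise}
\lim_{x\to\infty}c_x(s)=c(s)\quad\text{for each }s\in\Z.
\end{equation}
Proposition~\ref{prop:decay} gives $|c_x(s)|\ll\hgt_{N_x}(A^s)^{-1/(4d)}$, and Proposition~\ref{prop:moduli}.(i) says that $\hgt_{N_x}(A^s)\le T$ for $\ll T^{1/(8d)}$ values of $s\in I_x$. Splitting the heights into dyadic ranges, we obtain, uniformly in $x$,
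\[
\sum_{\substack{s\in I_x\\ \hgt_{N_x}(A^s)>T}}|c_x(s)|\ll\sum_{i\ge0}(2^{i+1}T)^{1/(8d)}(2^iT)^{-1/(4d)}\ll T^{-1/(8d)}.
\]
Given $\varepsilon>0$, fix $T$ such that the left-hand side is at most $\varepsilon$ for all $x$, and let $j_0$ be given by Proposition~\ref{prop:moduli}.(ii). Then
\begin{equation}\label{eq:tail}
\sum_{s\in I_x,\ |s|>j_0}|c_x(s)|\le\varepsilon\quad\text{for all sufficiently large }x.
\end{equation}
By \eqref{eq:pointwise} and Fatou's lemma, we also have $\sum_{|s|>j_0}|c(s)|\le\varepsilon$. So the series $\sum_{s\in\Z}c(s)$ converges absolutely. As $\varepsilon$ was arbitrary, \eqref{eq:pointwise} and \eqref{eq:tail} show that its sum is the limit on the left of \eqref{eq:limit}. It is also the limit on the right, because
\[
\frac1m\Bigl\|\sum_{j=0}^{m-1}U^jf\Bigr\|^2=\sum_{|s|<m}\Bigl(1-\frac{|s|}m\Bigr)c(s).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
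Apply Theorem~\ref{thm:limit} to $U_0=\omega(\gamma)$. Write $U=\omega(\gamma^a)$ and take $f=b(\gamma^a)$. The cocycle identity gives
\[
b(\gamma^{am})=f+Uf+\dots+U^{m-1}f\quad\text{for all }m\in\N,
\]
so the right-hand side of \eqref{eq:limit} is positive by condition (b). Therefore we can choose $x$ such that, for $\ell=\ell_x$ and $k=k_x$,
\[
\bigl(\theta_\ell b(\gamma^{ak}),\theta_\ell f\bigr)=\sum_{s=0}^{k-1}(U^s\theta_\ell f,\theta_\ell f)\ne0.
\]

Let $\omega_\ell:\Gamma\to Q$ be the action of $\Gamma$ on $\cH_\ell$, where $Q$ is a finite group of unitary operators (Lemma~\ref{lem:finite}). Then $\cH_\ell\rtimes Q$ is Euclidean-by-finite, and
\[
\Gamma\to\cH_\ell\rtimes Q,\qquad g\mapsto\bigl(\theta_\ell b(g),\omega_\ell(g)\bigr),
\]
is a homomorphism. It sends $\gamma^{ak}$ to a non-trivial translation, so it is injective on $\langle\gamma\rangle$. The restriction of $\theta_\ell b$ to $\ker\omega_\ell$, followed by a suitable real linear functional, verifies condition (ii) of Lemma~\ref{lem:vr}. Hence $\langle\gamma\rangle\vr\Gamma$.
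\end{proof}

\section{A cocycle for $\SU(n,1)$}\label{sec:cocycle}
The cohomology class in the next proposition is well known; see \cite{Kaz} and \cite[Chapter~VIII]{BW}. We construct it explicitly, because we need to know both its growth and that its values are Schwartz functions.

Let $(V_1,h_1),\dots,(V_r,h_r)$ be complex Hermitian spaces of dimension $n+1$, where $h_1$ has signature $(n,1)$ and the other forms are definite. Give $W=\bigoplus_jV_j$ the real symplectic form $\sum_jc_j\operatorname{Im}h_j$, for some non-zero real numbers $c_j$. Fix a symplectic isomorphism $W\cong\R^{2d}$, where $d=r(n+1)$.

\begin{prop}\label{prop:cocycle}
The inclusion of $G=\prod_j\SU(V_j)$ in $\Sp(2d,\R)$ lifts to a homomorphism $\omega:G\to\Mp(2d,\R)$. There is a cocycle $b:G\to\cS$ such that
\[
\lim_{m\to\infty}\frac1m\|b(g^m)\|^2=2\log\lambda(g)\quad\text{for all }g\in G,
\]
where $\lambda(g)$ is the spectral radius of $g$ on $V_1$.
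\end{prop}

\begin{proof}
A change of the isomorphism $W\cong\R^{2d}$ amounts to conjugation by an element of $\Mp(2d,\R)$. So we may use any symplectic coordinates, and we choose them separately on each $V_j$. For $j>1$, the simply connected compact group $\SU(V_j)$ lifts to the metaplectic group of $V_j$ and fixes a Gaussian function of norm $1$. Taking the tensor product with these Gaussians reduces the statement to the case $r=1$.

Thus let $G=\SU(n,1)$ be the group of the form $-|v_0|^2+|v_1|^2+\dots+|v_n|^2$, and let $K=\mathrm S(\mathrm U(1)\times\mathrm U(n))$. The Bargmann transform identifies the span of the Hermite functions in $\cS$ with $\C[z_0,\dots,z_n]$, in such a way that the monomials $z^\alpha/\sqrt{\alpha!}$ are orthonormal. Write $\partial_i=\partial/\partial z_i$, and let $E_{ij}$ denote the matrix units. In suitable coordinates, the derived metaplectic action of $\mathfrak{su}(n,1)$ is the restriction of the representation of $\mathfrak{gl}(n+1,\C)$ given by
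\begin{equation}\label{eq:fock}
E_{ij}\mapsto z_i\partial_j,\qquad E_{i0}\mapsto z_iz_0,\qquad E_{0j}\mapsto-\partial_0\partial_j,\qquad E_{00}\mapsto-z_0\partial_0-1,
\end{equation}
for $1\le i,j\le n$; see \cite[Section~VIII.2]{BW}. More precisely, this is so for one sign of $c_1$. The other sign is obtained by composing with complex conjugation on $G$, which does not change $\lambda$.

The fundamental group of $G$ is generated by the loop $t\mapsto\exp\bigl(2\pi it(E_{11}-E_{00})\bigr)$, $t\in[0,1]$, which lies in $K$. Since $E_{11}-E_{00}$ acts on the monomials with integer eigenvalues, this loop lifts to a loop in the metaplectic group. Hence $\omega$ exists.

Formulas \eqref{eq:fock} also define a representation on $\C[z_0^{\pm1},z_1,\dots,z_n]$. For $X=(X_{ij})\in\mathfrak{su}(n,1)$, set
\[
\beta(X)=X\cdot z_0^{-1}=\sum_{i=1}^nX_{i0}\,z_i.
\]
The first expression shows that $\beta([X,Y])=X\beta(Y)-Y\beta(X)$. The second shows that $\beta$ takes values in $\cS$ and vanishes on the Lie algebra of $K$. Consider the $\cS$-valued $1$-form on $G$ whose value at $g$ on the left-invariant vector field $X$ is $\omega(g)\beta(X)$. The identity for $\beta([X,Y])$ says that this form is closed. It vanishes along $K$, so its periods are zero. It is therefore the differential of a smooth map $b:G\to\cS$ with $b|_K=0$. As functions of $g'$, the maps $b(gg')-b(g)$ and $\omega(g)b(g')$ have the same differential and vanish at the identity. Thus $b$ is a cocycle, and $\|b(kgk')\|=\|b(g)\|$ for all $k,k'\in K$.

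Let $a_t=\exp\bigl(t(E_{10}+E_{01})\bigr)$. Then
\[
\omega(a_t)z_1=(\cosh t)^{-2}\,z_1\exp(z_0z_1\tanh t).
\]
Indeed, the Hermite coefficients of the right-hand side decay geometrically, so it belongs to $\cS$. It solves the equation $\dot y=(z_0z_1-\partial_0\partial_1)y$ with $y(0)=z_1$, and solutions in $\cS$ are unique because the operator is skew-symmetric. Hence $(\omega(a_t)z_1,z_1)=(\cosh t)^{-2}$. Since $b(a_t)=\int_0^t\omega(a_s)z_1\,ds$, we get
\[
\|b(a_t)\|^2=\int_0^t\!\!\int_0^t\frac{ds\,ds'}{\cosh^2(s-s')}=2\log\cosh t.
\]
Each $g\in G$ lies in $Ka_tK$ for some $t\ge0$, and then its operator norm $\|g\|$ is $e^t$. So $\|b(g)\|^2-2\log\|g\|$ is bounded on $G$, and the spectral radius formula completes the proof.
\end{proof}

\section{Arithmetic lattices with (VRC)}
We can now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Let $F$, $E$ and $h$ be the data defining $\Gamma$. Choose a non-zero $\delta\in E$ with $\bar\delta=-\delta$. Then
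\[
\langle v,w\rangle=\mathrm{Tr}_{E/\Q}\bigl(\delta\,h(v,w)\bigr)
\]
is a symplectic form on the $\Q$-vector space $V=E^{n+1}$, and it is preserved by $\SU(h,\cO_E)$. A symplectic basis identifies $V$ with $\Q^{2d}$, where $d=[F:\Q](n+1)\ge2$. The space $V\otimes_\Q\R$ is the orthogonal sum of the completions of $V$ at the infinite places of $E$. On each summand the symplectic form is a non-zero multiple of $\operatorname{Im}h$. So we are in the situation of Section~\ref{sec:cocycle}, with $V_1$ the summand at which $h$ is indefinite.

The subgroups $\cO_E^{n+1}$ and $\Z^{2d}$ of $V$ are commensurable. Hence, after conjugating $\Gamma$, we can find a torsion-free finite index subgroup $\Gamma_0\leqslant\SU(h,\cO_E)$ which is contained in $\Sp(2d,\Z)$ and projects isomorphically onto a finite index subgroup of $\Gamma$. Proposition~\ref{prop:cocycle} provides a homomorphism $\omega:\Gamma_0\to\Mp(2d,\Z)$ and a cocycle $b:\Gamma_0\to\cS$.

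Let $g\in\Gamma$ be loxodromic, and let $\gamma\in\Gamma_0$ project to a positive power of $g$. Since $\gamma$ is diagonalizable on $V_1$, it is semisimple as an $E$-linear map, and hence as a $\Q$-linear map. Moreover, $\lambda(\gamma)>1$. Thus $\gamma$ satisfies both conditions of Theorem~\ref{thm:criterion}, and $\langle\gamma\rangle\vr\Gamma_0$. By Lemma~\ref{lem:vr}, $\langle g\rangle\vr\Gamma$.

If $\Gamma$ is cocompact, this applies to every element of infinite order. Therefore $\Gamma$ has (VRC), again by Lemma~\ref{lem:vr}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
If $\Gamma$ is non-uniform, or if $n=2$, then $\Gamma$ is of the first type, and so it is virtually special by \cite{BHW}. If $\Gamma$ is cocompact and $n=3$, then it is virtually special by \cite{Agol}. In these cases it has (VRC) by \cite{Min}. We may therefore assume that $n\ge4$ and that $\Gamma$ is cocompact and defined by a pair $(\cA,*)$, as in Subsection~\ref{subsec:lattices}.

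By weak approximation, there is a totally negative $a\in F$ which is not a square at any of the finite places where $\cA$ ramifies. Then $E=F(\sqrt a)$ is totally imaginary. As $\cA$ has index at most $2$, the algebra $\cA\otimes_FE$ splits at every place, so it is isomorphic to $M_{n+1}(E)$. The tensor product of $*$ with the non-trivial automorphism of $E/F$ is an involution of the second kind on this matrix algebra. It is therefore the adjoint involution of a Hermitian form $h$ on $E^{n+1}$. At each real place of $F$, the form $h$ is equivalent, up to sign, to the Hermitian extension of the quadratic form defining $*$ there. After replacing $h$ by $-h$ if necessary, it has signature $(n,1)$ at the given place and is definite at the others.

An element of $\cA$ of reduced norm $1$ with $g^*g=1$ preserves $h$ and has determinant $1$. Any order of $\cA$ preserves an $\cO_E$-lattice in $E^{n+1}$. It follows that a torsion-free finite index subgroup $\Gamma_0\leqslant\Gamma$ embeds in $\SU(h,\cO_E)$, and hence in a lattice of the simplest type in $\PU(n,1)$. The embedding preserves eigenvalues, so every non-trivial element of $\Gamma_0$ has loxodromic image. By Theorem~\ref{thm:complex}, each such element satisfies condition (ii) of Lemma~\ref{lem:vr} in the complex hyperbolic lattice, hence in $\Gamma_0$. So all elements of infinite order in $\Gamma$ satisfy this condition, and $\Gamma$ has (VRC).
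\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:betti}]
The group $H$ is virtually torsion-free, and its elements of infinite order satisfy condition (ii) of Lemma~\ref{lem:vr}. This gives the first claim.

Suppose that the first Betti numbers of the finite index subgroups of $H$ are bounded. Choose a torsion-free finite index subgroup $H_0$ for which the maximum is attained. For every finite index subgroup $H_1\leqslant H_0$, the injective restriction map $\Hom(H_0,\R)\to\Hom(H_1,\R)$ is then bijective. Hence every homomorphism $H_1\to\R$ vanishes on $H_1\cap[H_0,H_0]$. Condition (ii) now forces $[H_0,H_0]$ to be trivial, so $H$ is virtually abelian.
\end{proof}

\begin{rem}
Our argument does not show that these lattices are virtually RFRS. The finite quotient $Q$ in the proof of Theorem~\ref{thm:criterion} depends on $\gamma$ and need not be solvable. The argument also says nothing about triality lattices, or about lattices in $\PU(n,1)$ which are not of the simplest type.
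\end{rem}

\begin{question}
Is every cocompact arithmetic lattice of the simplest type in $\PU(n,1)$ virtually RFRS?
\end{question}

\end{document}
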